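# Sharp field concentration between nearly touching inclusions of arbitrary conductivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Vogelius asked how their gradient estimate for composite media depends on the ellipticity constants. For two inclusions of conductivities $k_1,k_2$ at distance $\varepsilon$, the sharp answer was known for disks in the plane and in the limits $k_i\in\{0,\infty\}$. We obtain it in every dimension, for all smooth inclusions with nondegenerate contact, all conductivities, and derivatives of every order. We also identify the leading term of the concentrated field. The main tool is a local estimate, uniform in the contrast, which needs no convexity and allows variable anisotropic coefficients.

## 1. Introduction

Consider
$$\operatorname{div}(a\nabla u)=0\ \text{ in }\Omega\subset\mathbb R^n,\qquad a=k_i\text{ in }D_i\ (i=1,2),\qquad a=1\text{ elsewhere},\tag{1.1}$$
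where the inclusions $D_1,D_2$ are a distance $\varepsilon$ apart. Their complement is called the matrix. Derivatives of $u$ are always taken within each phase.

### 1.1. Previous results

**Fixed contrast.** Li–Vogelius [LV] and Li–Nirenberg [LN] bounded $\nabla u$ independently of $\varepsilon$. Dong–Xu [DX] and Kim [K] did so for higher derivatives. These results do not give the dependence on the ellipticity constants, which is problem (b) of [LV, p. 94].

**Two disks.** Estimates sharp in both $\varepsilon$ and $k_i$ are due to Ammari–Kang–Lim [AKL] and Ammari et al. [AKLLL]. Higher derivatives were treated by Dong–Li [DL], Ji–Kang [JK] and Dong–Yang [DY1]. These works use the explicit geometry of circles.

**Infinite contrast.** For $k_1=k_2=\infty$, the gradient blows up like $\varepsilon^{-1/2}$, $(\varepsilon|\log\varepsilon|)^{-1}$ and $\varepsilon^{-1}$ for $n=2$, $n=3$ and $n\ge4$ (Yun [Y], Bao–Li–Yin [BLY]). For $k_1=k_2=0$, Dong–Li–Yang [DLY1, DLY2] found the rate $\varepsilon^{(\alpha-1)/2}$, with $\alpha$ as in (1.3). The endpoint estimate for general shapes is due to Li–Zhao [LZ]. For $k_1=\infty$ and $k_2=0$ there is no blow-up [DY1]. The survey [DY2, §3.1] lists an asymptotic formula for the insulated gradient as missing.

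In elasticity, Li–Zhang [LZh] recently treated stiff disks. They also showed that the three-dimensional limiting rates persist when the contrast exceeds a suitable power of $1/\varepsilon$.

To my knowledge, no estimate for (1.1) that is sharp in both distance and contrast was known for $n\ge3$, even for balls, or for general shapes in the plane.

### 1.2. New results

Write $x=(x',x_n)$ and $d=n-1$. Balls in $\mathbb R^d$ are denoted by $B'_r$. For $k_1,k_2\in(0,\infty)$ put
$$\kappa=\min\{1,\ \max(k_1,k_2),\ \max(k_1^{-1},k_2^{-1})\}.$$
We call the regime *weak* if $k_1,k_2\le1$, *strong* if $k_1,k_2>1$, and *mixed* otherwise. In the mixed regime $\kappa=1$.

The first theorem is local. Let $f_2<f_1$ be smooth on $\mathbb R^d$, with graphs $\Gamma_2,\Gamma_1$, and put $\delta=f_1-f_2$. The phases are
$$P_1=\{x_n>f_1\},\qquad P_0=\{f_2<x_n<f_1\},\qquad P_2=\{x_n<f_2\}.$$
Set $k_0=1$. Let $A_0,A_1,A_2$ be smooth matrix fields with $A_i\xi\cdot\xi\ge|\xi|^2/\Lambda$. Assume that $A_i$ and $\nabla f_j$ have $C^\ell$ norms at most $\Lambda$. Consider weak solutions of
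$$\operatorname{div}\sigma=0,\qquad \sigma=k_iA_i\nabla u\ \text{ in }P_i.\tag{1.2}$$

**Theorem 1.** *Let $m\ge1$ and $0<b\le1$, and let $\ell=\ell(n,m)$ be large enough. Put $R=\min\{1,\kappa+\sqrt{\delta(x')}\}$. If $u$ solves (1.2) in $B_{bR}(x)$, then*
$$|\nabla^mu(x)|\le C R^{-m-\iota}\operatorname{osc}_{B_{bR}(x)}u,\qquad C=C(n,m,b,\Lambda).$$
*Here $\iota=1$ if the regime is strong and $x\in P_0$, and $\iota=0$ otherwise.*

Locally defined graphs can be extended by a cutoff. The theorem therefore applies to any number of uniformly smooth inclusions with disjoint closures. Indeed, by the interior ball condition, a ball of small fixed radius meets at most two of them, and their boundaries there are graphs over one plane. If all conductivities lie in $[K^{-1},K]$, we obtain the interior estimate
$$|\nabla^mu|\le CK^{m+1}\|u\|_{L^\infty},$$
with $C$ independent of $K$, the number of inclusions and their distances. By Theorem 2, the power $m+1$ is optimal for $n\ge4$.

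We now return to (1.1). Let $\Omega$ be a smooth bounded domain, simply connected if $n=2$. Let $D_1^*,D_2\Subset\Omega$ be smooth domains whose closures meet only at $0$. Assume that $\Omega_*=\Omega\setminus\overline{D_1^*\cup D_2}$ is connected. In a small ball $B_{4r_0}$, let $D_1^*=\{x_n>f_1^*\}$ and $D_2=\{x_n<f_2\}$, where
$$f_2=O(|x'|^2),\qquad f_1^*-f_2=Q(x')+O(|x'|^3),$$
and $Q$ is a positive definite quadratic form. Any two smooth convex bodies of positive curvature qualify.

For small $\varepsilon>0$ put $D_1=D_1^*+\varepsilon e_n$ and $f_1=f_1^*+\varepsilon$. The *gap* is $\{|x'|<r_0,\ f_2<x_n<f_1\}$. Fix an open set $\Omega'\Subset\Omega$ containing $\overline{D_1^*\cup D_2}$.

Let $0=\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of
$$\mathcal A=-Q^{-1}\operatorname{div}_{S}(Q\nabla_{S})\quad\text{on }L^2(S^{d-1},Q\,d\xi).$$
For $n=2$ this is the zero operator on $S^0=\{\pm1\}$. Define $\alpha_j\ge0$ by
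$$\alpha_j(\alpha_j+d)=\lambda_j,\qquad \alpha=\alpha_1.\tag{1.3}$$
Let $\mathcal Y$ be the space of $\lambda_1$-eigenfunctions orthogonal to the constants. Testing with the coordinate functions and summing gives $\lambda_1\le d-1$. Thus $\alpha=0$ for $n=2$, and $0<\alpha<1$ for $n\ge3$. Finally put
$$\rho=\sqrt\varepsilon+\kappa,\qquad \Theta=\begin{cases}1/\log(2+1/\rho),&n=3,\\1,&n\ge4.\end{cases}$$

**Theorem 2 (sharp rates).** *Let $m\ge1$, and let $u$ solve (1.1) with $|u|\le1$. For $x\in\Omega'$ and $t=\rho+|x|$,*
$$|\nabla^mu(x)|\le C\begin{cases}t^{\alpha-m}&\text{weak regime},\\ t^{-m}&\text{strong regime},\ n=2,\\ \Theta\, t^{-m-1}+t^{1-m}&\text{strong regime},\ n\ge3,\\ 1&\text{mixed regime}.\end{cases}$$
*Conversely, whenever $\rho\le\rho_0$, there is a solution with $|u|\le1$ such that the supremum of $|\nabla^mu|$ over the gap is at least $c$ times the value of this bound at $t=\rho$. The positive constants $C,c,\rho_0$ are independent of $\varepsilon,k_1,k_2$.*

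For example, for two balls in $\mathbb R^3$ of conductivity $k$, the optimal gradient bound is of order
$$(\sqrt\varepsilon+k)^{\sqrt2-2}\quad(k\ll1),\qquad\qquad\frac1{(\varepsilon+k^{-2})\,|\log(\varepsilon+k^{-2})|}\quad(k\gg1).$$

**Theorem 3 (leading term).** *Fix $\varphi\in C^\infty(\partial\Omega)$, and let $u$ solve (1.1) with boundary value $\varphi$. Let $\rho\to0$ with $\varepsilon/\rho^2\to\bar\varepsilon$. The following limits hold locally uniformly in $y\in\mathbb R^d$ and uniformly across the gap.*

*(a) In the weak regime, suppose $(k_1+k_2)/\rho\to\bar\kappa$. Then $\rho^{1-\alpha}\nabla u(\rho y,x_n)\to(\nabla V(y),0)$, where $V$ is the unique smooth solution of*
$$-\operatorname{div}\big((\bar\varepsilon+Q)\nabla V\big)+\bar\kappa(-\Delta)^{1/2}V=0,\qquad V(y)-|y|^\alpha Y_\varphi(y/|y|)\to0\ \text{ at infinity}.$$

*(b) In the strong regime with $n\ge3$, suppose $(k_1^{-1}+k_2^{-1})/\rho\to\bar\kappa$. Then $\rho^2\Theta^{-1}\nabla u(\rho y,x_n)\to(0,F(y))$, where $F$ is the unique smooth solution of*
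$$(\bar\varepsilon+Q)F+\bar\kappa(-\Delta)^{-1/2}F=J_\varphi,\qquad F=O(|y|^{-2})\ \text{ at infinity}.$$

*The maps $\varphi\mapsto Y_\varphi\in\mathcal Y$ and $\varphi\mapsto J_\varphi\in\mathbb R$ are linear and nonzero. They depend only on the touching configuration.*

For spheres in $\mathbb R^3$, an integral equation of type (b) was derived formally by Batchelor and O'Brien [BO].

All our estimates pass to the limits $k_i\to0,\infty$ at fixed $\varepsilon$. In particular, Theorem 3(a) with $\bar\kappa=0$ gives the leading term of the insulated gradient on its concentration scale. We assume smooth interfaces and no source term, whereas several of the works above need less regularity or allow sources.

The idea behind Theorem 1 is as follows. The thin layer has no uniform trace inequality. However, tangential derivatives of $u$ extend continuously into the better conductor, and the flux extends continuously into the worse one. Together they determine all derivatives in the layer. This gives a trace inequality for solutions with constant $1/\kappa$, so the curvature of the interfaces can be absorbed on scales below $\kappa$.

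## 2. Proof of Theorem 1

By reflection we may assume $k_1\ge k_2$, so that $\kappa^{-1}=\max\{1,k_1^{-1},k_2\}$. Since $\delta>0$, solutions are smooth up to the interfaces in each phase.

**Proposition 4.** *There is $\tau_0=\tau_0(n,m,\Lambda)>0$ with the following property. Put $h=\min\{1,\inf_{B_1'}\delta\}$ and $\mu=\max\{h,\kappa\}$. Suppose*
$$\|\nabla f_j\|_{C^\ell(B_1')}\le\tau\le\tau_0\mu,\qquad j=1,2.\tag{2.1}$$
*Let $u$ solve (1.2) in $B_2$ with $|u|\le1$. Then, in a ball of fixed radius about $0$, we have $|\nabla^mu|\le C/\mu$ in $P_0$ in the strong regime, and $|\nabla^mu|\le C$ in all other cases.*

The interfaces need not pass near $0$.

### 2.1. The energy estimate

This subsection uses only (2.1), $\mu\le1$, and one of the alternatives
$$\text{(i) }\ \mu\le\delta\text{ on }B_1',\qquad\qquad\text{(ii) }\ \mu\le\kappa.$$
These hypotheses persist, with the same $\mu$, when a ball $B_r(y)\subset B_1$ is rescaled to $B_1$.

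Let $S$ be $\{0,1,2\}$ or $\{0,2\}$. Under (i) we also allow $S=\{0\}$. Put $W_m=(\nabla u,\dots,\nabla^mu)$ and
$$E_m(B)=\sum_{i\in S}k_i\int_{P_i\cap B}|W_m|^2,\qquad \mathcal D_m=\sum_{i\notin S}\sup_{P_i\cap B_1}|W_m|^2 .$$

**Lemma 5.** *Given $m$, there are $p\in\mathbb N$ and $r,\tau_0>0$ such that, with $H=E_1(B_1)+\mu^{-1}\mathcal D_p$,*
$$|W_m|^2\le CH/k_i\ \text{ in }P_i\cap B_r\quad(i\in S\setminus\{0\}),\qquad |W_m|^2\le CH/\mu\ \text{ in }P_0\cap B_r.$$

*Proof.* **Step 1: algebraic identities.** Multi-indices $\beta$ refer to $x'$ only. For each interface put
$$\mathbf n_j=(-\nabla f_j,1),\qquad T_j=(\partial_l+\partial_lf_j\,\partial_n)_{l\le d}.$$
The fields $T_j$ act on traces on $\Gamma_j$ as differentiation in $x'$. Hence $T_j^\beta u$ and $T_j^\beta(\sigma\cdot\mathbf n_j)$ are continuous across $\Gamma_j$.

Write $*$ for linear or bilinear combinations whose coefficients are bounded in $C^1$. For any function $g$,
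$$T_j^\beta g-\partial^\beta g=\tau*(\nabla g,\dots,\nabla^{|\beta|}g).\tag{2.2}$$
In each phase the equation can be solved for $\partial_n^2u$. Induction on the number of vertical derivatives gives
$$W_{m+1}=*(\nabla\partial^\beta u)_{|\beta|=m}+*W_m.\tag{2.3}$$
In $P_0$, $\partial_nu$ is a combination of $\nabla'u$ and $\sigma_n$. So $W_m$ is a combination of $\partial^\beta u$, $1\le|\beta|\le m$, and $\partial^\beta\sigma_n$, $|\beta|\le m-1$.

By (2.2), replacing $\partial$ by $T_j$ and $\sigma_n$ by $\sigma\cdot\mathbf n_2$ in these two relations produces errors $\tau*W_{m+1}$ and $\tau*W_m$. For small $\tau_0$ we can move the errors to the left and invert. This yields
$$W_{m+1}=*T_jW_m+*W_m\ \text{ in each phase},\qquad W_m=*\Phi+*\Psi\ \text{ in }P_0,\tag{2.4}$$
where
$$\Phi=(T_1^\beta u)_{1\le|\beta|\le m},\qquad \Psi=\big(T_2^\beta(\sigma\cdot\mathbf n_2)\big)_{|\beta|\le m-1}.$$

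**Step 2: traces.** For a fixed $\zeta\in C_c^\infty(B_1)$, we claim that the traces from $P_0$ satisfy
$$\sum_{j=1,2}\|\zeta W_m\|^2_{H^{1/2}(\Gamma_j)}\le C\big(\mu^{-1}E_{m+1}(B_1)+\mathcal D_{m+1}\big).\tag{2.5}$$

Under (i), flatten the strip of height $\mu$ in $P_0$ adjacent to $\Gamma_j$, stretch it to height $1$, and apply the trace theorem.

Under (ii), note that $\zeta\Phi\in H^1(\{x_n>f_2\})$, because it is continuous across $\Gamma_1$. Likewise $\zeta\Psi\in H^1(\{x_n<f_1\})$. Each of these two domains has uniform trace inequalities onto *both* interfaces. By (2.4), the left side of (2.5) is at most
$$C\big(\|\zeta W_m\|_{H^1(P_0)}^2+\|\zeta W_m\|_{H^1(P_1)}^2+k_2^2\|\zeta W_m\|_{H^1(P_2)}^2\big).$$
Since $\max\{1,k_1^{-1},k_2\}\le\mu^{-1}$, this proves (2.5).

**Step 3: differentiating the equation.** Take $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and take $\zeta=1$ near its support. Let $|\beta|=m$. In each $P_i$ with $i\in S$, multiply $\operatorname{div}\partial^\beta\sigma=0$ by $\eta^2\partial^\beta u$ and integrate by parts. The volume terms sum to at least
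$$c\sum_{i\in S}k_i\int_{P_i}\eta^2|\nabla\partial^\beta u|^2-CE_m(B_1).$$
The phase $P_i$ contributes $\pm\int\eta^2(\partial^\beta u)(\partial^\beta\sigma\cdot\mathbf n_j)\,dx'$ on an adjacent interface $\Gamma_j$. By (2.2) and (2.4),
$$(\partial^\beta u)(\partial^\beta\sigma\cdot\mathbf n_j)=T_j^\beta u\;T_j^\beta(\sigma\cdot\mathbf n_j)+k_i\tau*W_m*(T_jW_m,W_m).\tag{2.6}$$

We use the inequality $|\int g_1\partial_lg_2|\le\|g_1\|_{H^{1/2}}\|g_2\|_{H^{1/2}}$. It shows that the last term of (2.6) contributes at most $Ck_i\tau\|\zeta W_m\|_{H^{1/2}(\Gamma_j)}^2$, with the trace taken from $P_i$. This is at most $C\tau_0(E_{m+1}(B_1)+\mathcal D_{m+1})$. For $i\ne0$ this follows from the ordinary trace theorem, and for $i=0$ from (2.5) and (2.1).

If $j\in S$, the first terms of (2.6) from the two sides of $\Gamma_j$ cancel. If $j\notin S$, move one tangential derivative from the flux onto $\eta^2T_j^\beta u$, which is controlled from $P_j$. The integral is then at most $C\mathcal D_{m+1}^{1/2}\|\zeta W_m\|_{L^2(\Gamma_j)}$, with the trace taken from $P_0$. We estimate this by (2.5) and Young's inequality.

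Sum over $\beta$ and use (2.3). For any $\theta>0$, and $\tau_0$ small depending on $\theta$, we get
$$E_{m+1}(B_{1/2})\le\theta E_{m+1}(B_1)+C_\theta X,\qquad X=E_m(B_1)+\mu^{-1}\mathcal D_{m+1}.\tag{2.7}$$

**Step 4: absorption.** We argue as in [S]. Put $I(B)=\sum_{i\in S}k_i\int_{P_i\cap B}|\nabla^{m+1}u|^2$. Applying (2.7) to $u(y+r\,\cdot)/r$ gives
$$r^{2m}I(B_{r/2}(y))\le\theta r^{2m}I(B_r(y))+C_\theta X\qquad\text{whenever }B_r(y)\subset B_1.$$
Let $Z=\sup\{r^{2m}I(B_r(y)):B_{2r}(y)\subset B_1\}$, which is finite. Covering $B_r(y)$ by boundedly many balls of radius $r/4$ centered in it gives $Z\le C(n,m)\theta Z+C_\theta X$. For small $\theta$ we conclude that $E_{m+1}(B_{1/2})\le CX$. By induction, $E_p(B_{2^{-p}})\le CH$ for any prescribed $p$.

**Step 5: pointwise bounds.** For $i\in S\setminus\{0\}$, apply the Sobolev embedding in $P_i$ after a cutoff.

In $P_0$, let $g$ be $W_m$ times a cutoff with small support. Extend $g$ into $P_j$ by
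$$\sum_{l<n}\partial_n^lg(x',f_j(x'))\,\frac{(x_n-f_j(x'))^l}{l!},$$
multiplied by a fixed cutoff in $x_n-f_j$. The extension lies in $H^n(\mathbb R^n)\subset L^\infty$. Its norm is controlled by $\|g\|_{H^n(P_0)}$ and the $L^2$ traces of the derivatives of $g$ of order at most $2n$. For $p=m+2n+1$, Step 4 and (2.5) bound these by $C(H/\mu)^{1/2}$. ∎

### 2.2. Proof of Proposition 4

We apply Lemma 5 at most three times. Each time we shrink the ball, and we take enough derivatives for the next application.

*Weak regime.* Here $k_1,k_2\le\kappa$ and $|P_0\cap B_1|\le C(h+\tau)\le C\mu$. With $S=\{0,1,2\}$, Caccioppoli's inequality gives $E_1\le C(\mu\sup_{P_0\cap B_1}|u|^2+\kappa)$. Hence
$$|W_m|\le C\Big(\sup_{P_0\cap B_1}|u|+(\kappa/\mu)^{1/2}\Big)\le C\quad\text{in }P_0.\tag{2.8}$$
This controls the Dirichlet data of $u$ on both interfaces. Schauder estimates give the bounds in $P_1$ and $P_2$.

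*The case $k_1>1$.* With $S=\{0,1,2\}$, Caccioppoli's inequality gives $E_1\le Ck_1$. So all the required derivatives are bounded in $P_1$.

On a smaller ball, let $U_1$ be a uniformly bounded and uniformly Lipschitz extension of $u|_{P_1}$. Test the equation with $\eta^2(u-U_1)$, which vanishes on $P_1$. For $S=\{0,2\}$ this gives $E_1\le C(1+k_2)$. Since $\mu^{-1}\le\max\{1,k_2\}$, we have $H\le C(1+k_2)$.

If $k_2\le1$, then $\mu=1$. Lemma 5 gives the bound in $P_0$, and Schauder estimates give it in $P_2$.

If $k_2>1$, Lemma 5 gives bounded derivatives in $P_2$ and $|W_m|^2\le Ck_2/\mu$ in $P_0$. This is the claim when $\mu=\kappa=1/k_2$.

It remains to treat $k_2>1$ and $\mu=h$. Extend $u|_{P_2}$ to $U_2$ as above, and put
$$U=\chi U_1+(1-\chi)U_2,\qquad\chi=\min\{1,(x_n-f_2)_+/h\}.$$
Then $U=u$ on $P_1\cup P_2$, and $\int|\nabla U|^2\le C/\mu$. Testing with $\eta^2(u-U)$ gives $H\le C/\mu$ for $S=\{0\}$. Thus $|W_m|\le C/\mu$ in $P_0$. ∎

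### 2.3. Rescaling

Translate so that $x=0$, and put $\delta_0=\delta(0)$. A linear shear preserves the class of equations. So we may assume $\nabla f_j(0)=0$ for the interface vertically nearer to $0$. Since $\delta>0$ has bounded Hessian, $|\nabla\delta|\le C\sqrt\delta$.

Rescale $B_s$ to $B_1$, where $s=\theta^2R$ and $\theta$ is small and fixed. The rescaled graphs satisfy the first inequality of (2.1) with $\tau=C(s+\sqrt{\delta_0})$.

If $\sqrt{\delta_0}\le\theta\kappa$, then $\tau\le C\theta\kappa$ and $\kappa\ge R/2$.

Otherwise $s\le2\theta\sqrt{\delta_0}$, and so $\delta\ge\delta_0/2$ on $B'_{2s}$. There are two subcases.

- If $\delta_0\le20s$, the rescaled thickness satisfies $h\ge\delta_0/(20s)\ge\sqrt{\delta_0}/(40\theta)$. Hence $\tau\le C\theta h$.
- If $\delta_0>20s$, the farther interface misses $B_{2s}$. Replace it by a distant horizontal plane. Then $h=1$ and $\tau\le Cs$.

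In every case $\tau\le C\theta\mu$ and $\mu\ge R/2$. Proposition 4, applied to $u$ minus a constant, proves Theorem 1. ∎

In the weak regime, (2.8) gives a refinement that we use in §3.4. For $x\in P_0$ and $B=B_{bR}(x)$,
$$|\nabla^mu(x)|\le CR^{-m}\big(\operatorname{osc}_{P_0\cap B}u+(\kappa/R)^{1/2}\operatorname{osc}_Bu\big).\tag{2.9}$$

## 3. Two inclusions: the weak regime

From now on $u$ solves (1.1) and $|u|\le1$. Put $\omega(r)=\operatorname{osc}_{B_r\cap\Omega}u$. In every regime,
$$|\nabla^mu(x)|\le Ct^{-m-\iota}\omega(2t),\qquad x\in\Omega',\quad t=\rho+|x|,\tag{3.1}$$
where $\iota=1$ in the matrix in the strong regime, and $\iota=0$ otherwise.

Indeed, if $x$ is near $0$ and $|x_n|\le\rho+|x'|$, then $R\asymp t$ in Theorem 1. For the other $x$ near $0$, a ball $B_{ct}(x)$ lies in one inclusion. Away from $0$ only one interface is present locally, and Theorem 1 applies with $R=1$.

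Estimate (3.1) proves the upper bounds of Theorem 2 in the mixed regime, in the weak regime for $n=2$, and whenever $\rho$ is bounded below. So we may assume that $\rho$ is small.

Let $q_j(x')=a\nabla u\cdot\mathbf n_j$ be the flux on $\Gamma_j$. For the rest of this section, $k_1,k_2\le1$.

### 3.1. Reduction to a degenerate equation

The reduction to $\mathcal L=\operatorname{div}(Q\nabla\,\cdot)$ follows the approach of [DLY1, DLY2].

Put $v(x')=u(x',f_2(x'))$, $s=|x'|\le r_0$ and $t=\rho+s$. Suppose $|\nabla^ju|\le wt^{-j}$ for $1\le j\le3$ on the vertical segment of the gap over $x'$. Since $\delta\le Ct^2$ and $|\nabla f_j|\le Ct$, Taylor's formula at the lower endpoint gives
$$q_1-q_2=\delta\,\partial_n^2u-\nabla\delta\cdot\nabla'u+O(wt).$$
Also $\partial_n^2u=-\Delta'u$, $\nabla v=\nabla'u+O(w)$ and $\Delta v=\Delta'u+O(w/t)$. Therefore
$$\operatorname{div}(\delta\nabla v)+q_1-q_2=O(wt).\tag{3.2}$$

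By (3.1) we may take $w=C\omega(Ct)$. Computing the flux from inside the inclusions gives $|q_j|\le C\kappa w/t$. Moreover $|\delta-Q|\le\varepsilon+Ct^3$ and $|\nabla(\delta-Q)|\le Ct^2$. Hence
$$|\mathcal Lv|\le C(\rho/t+t)\,\omega(Ct).\tag{3.3}$$

Put $\gamma=(1-\alpha)/2$. Fix $\alpha'\in(\alpha,1)$ such that no $\alpha_j$ lies in $(\alpha,\alpha']$. For functions on the sphere, $\|\cdot\|$ is the norm of $L^2(S^{d-1},Q\,d\xi)$, and $\Pi$ is the orthogonal projection onto $\mathcal Y$.

**Lemma 6.** *Let $v$ be bounded and smooth in $0<|x'|\le r$, with $|\mathcal Lv|\le G(s):=b_-s^{-\gamma}+b_+s^{\alpha'}$ and $b_\pm\ge0$. There are $c_0\in\mathbb R$ and $Y\in\mathcal Y$ such that, for $s\le r/2$,*
$$\|\Pi v(s\,\cdot)-s^\alpha Y\|\le CG(s),$$
$$|v(s\xi)-c_0-s^\alpha Y(\xi)|\le CG(s)+C(s/r)^{\alpha'}\big(\operatorname{osc}v+G(r)\big).$$

*Proof.* With $z=\log s$ we have $\mathcal L=Q(\xi)(\partial_z^2+d\,\partial_z-\mathcal A)$. Split $\mathcal Lv$ into two parts bounded by the two terms of $G$, and extend them by zero.

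Consider the part with exponent $\nu\in\{-\gamma,\alpha'\}$. Solve the $j$-th mode by convolution in $z$ with the fundamental solution
$$-\frac{\min\{e^{\alpha_jz},e^{-(d+\alpha_j)z}\}}{2\alpha_j+d}\quad\text{if }\alpha_j>\nu,\qquad\frac{e^{\alpha_jz}-e^{-(d+\alpha_j)z}}{2\alpha_j+d}\,\mathbf 1_{z>0}\quad\text{if }\alpha_j<\nu.$$
These kernels are bounded by $Ce^{\nu z-c|z|}$, uniformly in $j$. Adding the two solutions gives $v_1$ with $\mathcal Lv_1=\mathcal Lv$ and $\|v_1(s\,\cdot)\|\le CG(s)$. Interior estimates on dyadic annuli then give $|v_1|\le CG$.

The difference $v-v_1$ solves the homogeneous equation and is $O(s^{-\gamma})$. Since $\gamma<d$, it contains no mode $s^{-d-\alpha_j}$. So it equals $c_0+s^\alpha Y$ plus modes $s^{\alpha_j}$ with $\alpha_j>\alpha'$. By orthogonality, the sum of the latter has norm at most $C(s/r)^{\alpha'}(\operatorname{osc}v+G(r))$. Interior estimates make this bound pointwise. ∎

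Let $M=1+\sup_{r\ge\rho}r^{-\alpha}\omega(r)$, which is finite. Set $G_\rho(s)=\rho^\alpha(\rho/s)^\gamma+s^{\alpha'}$. Then $\rho t^{\alpha-1}+t^{\alpha+1}\le CG_\rho(s)$. So (3.3) and Lemma 6 give, for $s\le r_0/2$,
$$|v(s\xi)-c_0-s^\alpha Y(\xi)|+\|\Pi v(s\,\cdot)-s^\alpha Y\|\le CMG_\rho(s).\tag{3.4}$$

### 3.2. The upper bound

By (3.1), it suffices to prove $M\le C$. This is trivial for $n=2$, so let $n\ge3$. We claim that in the gap and in both inclusions
$$|u(x)-c_0|\le C\|Y\|\,|x|^\alpha+CMG_\rho(|x|).\tag{3.5}$$

In the closed gap with $\rho\le|x|\le r_0/2$, this follows from (3.4), because the vertical variation of $u$ is at most $CMt^{\alpha+1}$. For $|x|\le\rho$, use (3.4) at $s=\rho$ and the bound $\omega(2\rho)\le CM\rho^\alpha$. For $|x|\ge r_0/2$, use (3.4) at $s=r_0/2$ and $|u|\le1$. In particular (3.5) holds on $\partial D_i$.

To pass into $D_i$, note first that $|x|^{-\gamma}$ is superharmonic. Next, the Poisson kernel of $D_i$ is at most $C\operatorname{dist}(x,\partial D_i)|x-y|^{-n}$. So for $0<\nu<1$, the harmonic extension of $|y|^\nu$ is at most
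$$|x|^\nu+C\operatorname{dist}(x,\partial D_i)^\nu\le C|x|^\nu.$$
This proves (3.5).

Let $L>1$ and $r_1\le r_0/2$. By (3.4) at $s=r_1$,
$$\|Y\|\le Cr_1^{-\alpha}+CM\big((\rho/r_1)^{\alpha+\gamma}+r_1^{\alpha'-\alpha}\big).$$
For $\rho\le r\le r_1/L$, the maximum principle gives $\omega(r)\le\operatorname{osc}_{\partial B_{Lr}}u$. Hence, by (3.5),
$$r^{-\alpha}\omega(r)\le CL^\alpha r_1^{-\alpha}+CM\Big(L^{-\gamma}+L^\alpha r_1^{\alpha'-\alpha}+L^\alpha(\rho/r_1)^{\alpha+\gamma}\Big).$$
Choose $L$ large, then $r_1$ small. For all small $\rho$, the coefficient of $M$ is at most $1/2$. For $r\ge r_1/L$ we use $\omega\le2$. Thus $M\le C$.

### 3.3. The profile

Let $u=\varphi$ on $\partial\Omega$, with $|\varphi|\le1$ by linearity. Let $\mathcal H$ be the Hilbert space of functions on $\Omega_*$ that have finite Dirichlet integral and vanish on $\partial\Omega$. Let $u_*$ minimize the Dirichlet integral on $\Omega_*$ with boundary value $\varphi$ on $\partial\Omega$. It is bounded, by truncation.

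As $\rho\to0$, the solution $u$ converges to $u_*$ in the matrix, smoothly away from $0$. Indeed, by (3.1) every subsequential limit is bounded and harmonic, with zero Neumann data on the inclusions. Such a function is determined by $\varphi$. This follows from Caccioppoli's inequality, because cutting off near $0$ at scale $s$ costs $O(s^{n-1})$.

Let $v_*$ be the trace of $u_*$ on $\Gamma_2$. In (3.4), let $\rho\to0$ and then $s\to0$. We obtain
$$Y\to Y_\varphi:=\lim_{s\to0}s^{-\alpha}\Pi v_*(s\,\cdot).$$

By §3.2, the functions $\rho^{-\alpha}(u(\rho\,\cdot)-c_0)$ are $O((1+|y|)^\alpha)$, and their derivatives of all orders are locally bounded in each phase. Along a subsequence, their traces on both interfaces converge smoothly to one function $V$. By (3.4), $|V-|y|^\alpha Y_\varphi|\le C|y|^{-\gamma}$.

The limits in the two inclusions are harmonic in half-spaces and grow sublinearly. So they are the Poisson extensions of $V$. It follows that
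$$\rho^{-\alpha}(q_1-q_2)(\rho y)\to-\bar\kappa(-\Delta)^{1/2}V(y),$$
and (3.2) becomes the equation in Theorem 3(a). The flux condition and the second derivative bound give $\partial_nu=O(t^\alpha)$ in the gap. This yields the stated limit of $\nabla u$.

For uniqueness, the difference $W$ of two solutions tends to $0$ at infinity. At a positive maximum, $-\operatorname{div}((\bar\varepsilon+Q)\nabla W)\ge0$ and $(-\Delta)^{1/2}W>0$. The same applies to $-W$, so $W=0$ if $\bar\kappa>0$. If $\bar\kappa=0$, then $\bar\varepsilon=1$ and the usual maximum principle applies. Hence the whole family converges.

### 3.4. Some $Y_\varphi$ is nonzero

Let $\mathcal C_r=\{|x'|<r,\ f_2<x_n<f_1^*\}$, with $r$ small. Constants in this subsection are independent of $r$ and $\varphi$.

*A local solution.* Fix $Y_0\in\mathcal Y$ with $\|Y_0\|=1$. Put $z_0=s^\alpha Y_0$, so that $\mathcal Lz_0=0$. Let $z=z_0+\phi$ minimize the Dirichlet integral on $\mathcal C_r$ subject to $\phi=0$ on $|x'|=r$. Then
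$$|z|\le Cr^\alpha,\qquad \int|\nabla\phi|^2=-\int\nabla z_0\cdot\nabla\phi.$$

For $0<\vartheta<1$ put $\hat\phi(x',\vartheta)=\phi(x',f_2+\vartheta(f_1^*-f_2))$. In these coordinates,
$$dx=Q\,(1+O(r))\,dx'd\vartheta,\qquad \nabla'\hat\phi=\nabla'\phi+O(r|\nabla\phi|).$$
Moreover $\int Q\nabla z_0\cdot\nabla'\hat\phi\,dx'=0$ for almost every $\vartheta$. The origin contributes nothing to this identity because $\phi$ is bounded. Therefore
$$\|\nabla\phi\|_{L^2}\le Cr\|\nabla z_0\|_{L^2(\mathcal C_r)}\le Cr^{1+\alpha+d/2}.$$

On $r/20<|x'|<r$ the thickness is comparable to $r^2$. The Poincaré and trace inequalities there give $\int|\hat\phi(x',0)|^2dx'\le C\|\nabla\phi\|_{L^2}^2$. So there is $s_0\in(r/20,r/10)$ with
$$\|\hat\phi(s_0\,\cdot,0)\|\le Cr^{\alpha+1}.\tag{3.6}$$

*Runge approximation.* Let $g\in L^2(\mathcal C_r\setminus\mathcal C_{r/2})$ be orthogonal to $u_*$ for every $\varphi$. Let $w\in\mathcal H$ solve $\int\nabla w\cdot\nabla\psi=\int g\psi$ for all $\psi\in\mathcal H$. Then
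$$0=\int gu_*=-\int_{\partial\Omega}\varphi\,\partial_\nu w\qquad\text{for all }\varphi.$$
So $w$ has zero Cauchy data on $\partial\Omega$. By unique continuation, it vanishes on the connected set $\Omega_*\setminus\overline{\mathcal C_r}$. Extending $z$ to an element of $\mathcal H$, we get $\int gz=\int_{\mathcal C_r}\nabla w\cdot\nabla z=0$.

Thus $z$ is a limit of functions $u_*$ in $L^2(\mathcal C_r\setminus\mathcal C_{r/2})$. By local estimates at $|x'|=3r/4$ and the maximum principle, we can choose $\varphi$ with
$$|u_*-z|\le r^{\alpha+1}\quad\text{in }\mathcal C_{3r/4}.\tag{3.7}$$

*The leading coefficient.* Put $\omega_*(s)=\operatorname{osc}_{\mathcal C_s}u_*$ and $M_*=\sup_{s\le r/2}s^{-\alpha}\omega_*(s)$. By §3.2, $M_*$ is finite. Passing to the limit in (2.9) gives $|\nabla^ju_*|\le Cs^{-j}\omega_*(2s)$. The computation of §3.1, with $\rho=0$ and $q_j=0$, then gives $|\mathcal Lv_*|\le CM_*s^{\alpha+1}$ for $s\le r/4$. The vertical variation of $u_*$ obeys the same bound.

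Apply Lemma 6 with radius $r/4$, $b_-=0$ and $b_+=CM_*$. Its coefficient $Y$ is $Y_\varphi$. Since $\omega_*(3r/4)\le Cr^\alpha$, its two estimates give, in turn,
$$\|Y_\varphi\|\le C+CM_*r^{\alpha'-\alpha},\qquad M_*\le C+CM_*r^{\alpha'-\alpha}.$$
So $M_*\le C$ for small $r$. The first estimate of Lemma 6 at $s_0$, together with (3.6) and (3.7), now gives $\|Y_\varphi-Y_0\|\le Cr^{\alpha'-\alpha}$. Hence $Y_\varphi\ne0$ for small $r$. This completes the proof of Theorem 3(a). ∎

## 4. The strong regime for $n\ge3$

### 4.1. The upper bound

Let $c_i$ be the mean of $u$ on $\partial D_i$. Put $J=c_1-c_2$ and $N=\operatorname{osc}_{D_1\cup D_2}u$, so that $|J|\le N\le2$.

Let $\psi$ be harmonic in $\Omega\setminus\overline{D_2}$, equal to $0$ on $\partial D_2$ and to $1$ on $\partial\Omega$. In the matrix, the maximum principle gives
$$|u-c_2|\le N+2\psi\le N+C\operatorname{dist}(x,D_2).$$
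Hence $\omega(2t)\le C(N+t^2)$ for $t\ge\rho$, and (3.1) becomes
$$|\nabla^mu|\le Ct^{-m-\iota}(N+t^2).\tag{4.1}$$
It remains to show $N\le C\Theta$. This is trivial for $n\ge4$, but we need the next two estimates for all $n\ge3$.

The Neumann function of $D_i$ is $O(|x-y|^{2-n})$. Since $k_i^{-1}\le\rho$, (4.1) bounds the interior normal derivative of $u$ at $y\in\partial D_i$ by $C(N\rho^{1/2}|y|^{-3/2}+\rho)$. Also
$$\int_{\partial D_i}|x-y|^{2-n}|y|^{-3/2}\,dS_y\le C|x|^{-1/2}.$$
Thus
$$|u-c_i|\le C\big(N(\rho/|x|)^{1/2}+\rho\big)\quad\text{in }\overline{D_i}.\tag{4.2}$$

On a vertical segment of the gap, $u$ differs from its affine interpolant by at most $C\delta^2t^{-3}\le Ct$. Let $L$ be large and $\rho$ small depending on $L$. On $\partial B_{L\rho}$ and on $D_i\setminus B_{L\rho}$, the function $u$ then lies within $C(NL^{-1/2}+L\rho)$ of the interval between $c_1$ and $c_2$. By the maximum principle, the same holds inside $B_{L\rho}$. Fixing $L$ large gives
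$$N\le2|J|+C\rho.\tag{4.3}$$

Now let $n=3$. For $\rho\le|x'|\le r_0$ we have $\delta\asymp t^2$, and (4.1) and (4.2) give
$$q_j=\frac{u(x',f_1)-u(x',f_2)}{\delta}+O\Big(\frac Nt+t\Big)=\frac J\delta+O\Big(\frac{N\rho^{1/2}}{t^{5/2}}+\frac\rho{t^2}+\frac Nt+t\Big).$$
The disk $|x'|<\rho$ carries flux $O(N+\rho^2)$. With $m_Q=\int_{S^1}Q^{-1}$, we obtain for $\rho\le r\le r_0$
$$\int_{|x'|<r}q_j\,dx'=m_QJ\log(r/\rho)+O(N+\rho|\log\rho|+r^2).\tag{4.4}$$
The total flux through $\partial D_j$ is zero, and $\nabla u$ is bounded on the rest of $\partial D_j$. Taking $r=r_0$ gives $|J|\le C\Theta$. By (4.3), $N\le C\Theta$.

### 4.2. The limit of $J/\Theta$

Fix $\varphi$ and let $\rho\to0$. Along a subsequence, $J/\Theta\to J_*$ and $c_i\to c_i^*$, and $u$ converges smoothly away from $0$ to a bounded harmonic function $u_*$ on $\Omega_*$. By (4.2), $u_*=c_i^*$ on the boundary of the $i$-th inclusion. Let $\mathcal F_i$ be the integral of $\partial_\nu u_*$ over that boundary, with $\nu$ exterior to $\Omega_*$.

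For $n\ge4$, the bound $|\nabla u|\le C|x|^{-2}$ is integrable on the interfaces. Dominated convergence gives
$$\mathcal F_1=\mathcal F_2=0,\qquad c_1^*-c_2^*=J_*.$$
For $n=3$ we have $N\to0$ and $|\nabla u_*|\le C$. Letting $\rho\to0$ and then $r\to0$ in (4.4) gives
$$c_1^*=c_2^*,\qquad \mathcal F_2=-\mathcal F_1=m_QJ_*.$$

The section $|x'|=s$ of the touching gap has area $O(s^n)$. So the origin contributes nothing to Green's formula for bounded functions with gradient $O(|x|^{-2})$.

In both cases, the difference of two subsequential limits therefore has Dirichlet integral $\sum_i(c_i^*-\tilde c_i^*)(\mathcal F_i-\tilde{\mathcal F}_i)=0$. Thus $u_*$ and $J_\varphi:=J_*$ are uniquely determined, and they are linear in $\varphi$.

Let $g_i$ be the bounded harmonic function on $\Omega_*$ that equals $1$ on the boundary of the $i$-th inclusion and $0$ on the rest of $\partial\Omega_*\setminus\{0\}$. Boundary estimates on the scale of the gap give $|\nabla g_i|\le C|x|^{-2}$.

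By unique continuation, $\partial_\nu g_1$ and $\partial_\nu g_2$ are linearly independent on $\partial\Omega$. By Hopf's lemma both are negative. Choose $\varphi$ with
$$\int_{\partial\Omega}\varphi\,\partial_\nu g_1=0\ne\int_{\partial\Omega}\varphi\,\partial_\nu g_2.$$
Suppose $J_\varphi=0$. Then $c_1^*=c_2^*=c^*$ and $\mathcal F_1=\mathcal F_2=0$. Green's formula gives $\int_{\partial\Omega}(\varphi-c^*)\partial_\nu g_i=0$ for $i=1,2$. The first identity forces $c^*=0$, which contradicts the second. So $J_\varphi\ne0$.

### 4.3. The profile

By (4.1), along a subsequence, $\rho^2\Theta^{-1}q_2(\rho y)$ converges smoothly to some $F$ with $|F|\le C(1+|y|)^{-2}$.

For $|x'|=O(\rho)$, the estimate (4.1) inside the inclusions bounds the tangential derivatives of $u$ on the interfaces by $C\Theta/\rho$. The variation of $\nabla u$ across the gap is also $O(\Theta/\rho)$. Hence $\rho^2\Theta^{-1}\nabla u\to(0,F)$ in the gap, and the rescaled flux $q_1$ has the same limit $F$.

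After passing to a further subsequence, $1/(k_i\rho)\to\bar\kappa_i$. Also, in the $i$-th inclusion, $\Theta^{-1}(u(\rho\,\cdot)-c_i)$ converges to a harmonic function $U_i$ on a half-space. It tends to $0$ at infinity by (4.2), and $\partial_nU_i=\bar\kappa_iF$ on the boundary. Therefore, on $\mathbb R^d$,
$$U_1=-\bar\kappa_1(-\Delta)^{-1/2}F,\qquad U_2=\bar\kappa_2(-\Delta)^{-1/2}F.$$
Integrating $\partial_nu$ across the gap gives $J_\varphi+U_1-U_2=(\bar\varepsilon+Q)F$. This is the equation in Theorem 3(b).

For uniqueness, suppose $F$ solves the homogeneous equation. The case $\bar\kappa=0$ is immediate. Otherwise $W=(-\Delta)^{-1/2}F$ tends to $0$ at infinity. At a positive maximum of $W$ we have $F=(-\Delta)^{1/2}W>0$, which contradicts $(\bar\varepsilon+Q)F+\bar\kappa W=0$. The same applies to $-W$, so $F=0$. Theorem 3 is proved. ∎

## 5. Completion of the proof of Theorem 2

**Lower bounds.** Consider the weak regime, or the strong regime with $n\ge3$. Fix $\varphi$ with $|\varphi|\le1$ and $Y_\varphi\ne0$, respectively $J_\varphi\ne0$. Let $\lambda=\rho^{1-\alpha}$, respectively $\lambda=\rho^2/\Theta$.

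If the lower bound fails, there is a sequence with $\rho\to0$ and
$$\lambda\rho^{m-1}\sup_{\rm gap}|\nabla^mu|\to0.$$
Pass to a subsequence along which $\bar\varepsilon$ and $\bar\kappa$ exist. Put $g_\rho(y)=\lambda\nabla u(\rho y,f_2(\rho y))$, taken from the matrix side.

By the chain rule, $\nabla^{m-1}g_\rho\to0$ locally uniformly. Here the terms containing $\nabla^ju$ with $j<m$ are $O(\rho)$, by the upper bounds. So the limit $(\nabla V,0)$ or $(0,F)$ is a polynomial. It tends to zero at infinity by the upper bounds, and hence vanishes. This forces $Y_\varphi=0$ or $J_\varphi=0$, a contradiction.

**The strong regime for $n=2$.** We use the classical conjugate $\tilde u$, defined by $\nabla\tilde u=(a\nabla u)^\perp$. It solves (1.1) with conductivities $1/k_i$. These lie in the weak regime and give the same $\rho$.

Choose a smooth simply connected $\Omega''$ with $\Omega'\Subset\Omega''\Subset\Omega$. On $\partial\Omega''$ we have $|\nabla\tilde u|=|\nabla u|\le C$. By the maximum principle, $\operatorname{osc}_{\Omega''}\tilde u\le C$. So (3.1) gives
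$$|\nabla^mu|\le|\nabla^m\tilde u|\le Ct^{-m}.$$

Conversely, take the solution with conductivities $1/k_i$ and the fixed smooth datum that attains the weak lower bound. Its gradient is uniformly bounded on $\partial\Omega$, so its conjugate has bounded oscillation in $\Omega$. The conjugate solves the problem with conductivities $k_i$, and its derivatives have the same size in the matrix. After normalization, it attains the bound $c\rho^{-m}$. ∎
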